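\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Comp}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Cs}{\mathrm C^*}
\newcommand{\Mat}{\mathrm M}
\newcommand{\M}{\mathcal M}

\begin{document}

\title{Simple separable C*-algebras with any prescribed number of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Simple C*-algebras, generators, AH algebras, real rank zero, stable rank one}

\begin{abstract}
For each $k\in\{2,3,\dots,\infty\}$, we construct a simple unital separable AH algebra whose least number of self-adjoint generators is exactly $k$. We also show that if quasitraces are traces (for instance, in the exact case), then separable C*-algebras of real rank zero, and simple separable C*-algebras of stable rank one, are singly generated.
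\end{abstract}

\maketitle

\section{Introduction}

Kadison's question \cite{Kad}, whether a von Neumann algebra with separable predual must have a single generator, has recently been answered affirmatively \cite{OAI}. For a C*-algebra $A$, let $\gen(A)$ be the least number of self-adjoint elements which generate $A$, so that $A$ is singly generated exactly when $\gen(A)\le2$. Among separable unital C*-algebras, this holds for the UHF-absorbing and the $\mathcal Z$-absorbing ones (\cite{OZ}, \cite{TW}). Simplicity is not enough: Elliott, Li, and Niu \cite{ELN1} found simple unital AH algebras with $\gen(A)\ge3$. Their examples are finitely generated, by \cite{Th2}. Hayes \cite{Hay} then constructed a W*-bundle whose fibres are not all generated by any one finite set of sections. Our first result determines the range of $\gen$ on simple noncommutative C*-algebras (Theorems \ref{finite} and \ref{infinite}, Proposition \ref{ranks}).

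\begin{thm}\label{A}
For every $k\in\{2,3,\dots,\infty\}$, there is a simple unital separable AH algebra $A$, with a unique tracial state, such that $\gen(A)=k$. For $k=3$, it can be chosen to have stable rank two and real rank one. For $k=\infty$, it can be chosen so that no finite tensor power of $A$ is finitely generated.
\end{thm}

As in \cite{ELN1}, which builds on \cite{Vil} and \cite{Toms}, an Euler class forces the off-diagonal entries of a would-be generating set to vanish at some point. We let the invariant line vary, by working on a projective bundle, and this makes the lower bound meet the upper bound given by general position. Passing to the limit, we find that every subalgebra with too few generators has a finite-dimensional representation. (For related obstructions to divisibility, see \cite{RR}.)

It is asked in \cite{ELN1} whether a counterexample can have real rank zero, or be simple with stable rank one. We show that it cannot, under the following condition on $A$:
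\begin{enumerate}
\item[(T)] every bounded $2$-quasitrace on a hereditary sub-C*-algebra of $A$ is a trace.
\end{enumerate}
Every exact C*-algebra satisfies (T) (\cite{Haa}; see also \cite[Remark 2.29]{BK}).

\begin{thm}\label{B}
Let $A$ be a separable C*-algebra of real rank zero satisfying \textup{(T)}. Then $A$ is singly generated, and its generators are dense in $A$.
\end{thm}

\begin{thm}\label{C}
Let $A$ be a simple separable C*-algebra of stable rank one satisfying \textup{(T)}. Then $A$ is singly generated. If $A$ is unital, then its generators are dense in $A$.
\end{thm}

By the case $k=3$ of Theorem \ref{A}, neither rank hypothesis can be weakened by one. The closest earlier results are in \cite{ELN2}, where single generation is proved for simple separable unital tracial algebras with strict comparison. Theorem \ref{B} is also proved there, for algebras which in addition are unital, pure, and of stable rank one. See also \cite{BCC} and \cite{Ma}, and, for diagonal AH algebras and certain crossed products, \cite{LNR} and \cite{ELN3}. We assume neither comparison nor divisibility. We have not been able to remove (T); see Remark \ref{open}.

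The outline of the proof of Theorems \ref{B} and \ref{C} is that of \cite{ELN2}: approximate in trace using a bounded number of elements, store the error in a few more, and compress to two by means of matrices. Three things are different. The error is stored using only the comparison of large multiples (Proposition \ref{store}). The tracial approximation is reduced, by incremental patching in the manner of Popa \cite{Popa}, to a single free group factor, to which \cite{OAI} applies. Finally, stable rank one is shown to imply real rank zero modulo Cuntz-null sequences (Proposition \ref{Q}); for tracially null sequences this is due to Fu \cite{Fu}.

\section{Villadsen's construction of the second type}\label{construction}

\subsection{Complex projective spaces}
We use the following standard facts (see \cite{BT}). The integral cohomology ring of $\Comp\mathrm P^d$ is $\mathbb Z[x]/(x^{d+1})$, where $x$ is the first Chern class of the tautological line bundle. If the top Chern class of a vector bundle is nonzero, then every section vanishes somewhere. If $E$ is a sum of $r$ line bundles over $X$, with first Chern classes $\alpha_1,\dots,\alpha_r$, then the space $\mathbb P(E)$ of lines in $E$ has
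\begin{equation}\label{pb}
\mathrm H^*(\mathbb P(E))=\mathrm H^*(X)[t]/(P(t)),\qquad P(t)=\prod_{i}(t-\alpha_i),
\end{equation}
where $t=c_1(\Lambda)$ and $\Lambda$ is the tautological line bundle.

\subsection{The product space}
Fix integers $d_1,d_2,\ldots\ge0$. Let $X_0$ be a point, and let $X_n=X_{n-1}\times\Comp\mathrm P^{d_n}$. For $j\le n$, denote by $L_j$ the pullback to $X_n$ of the tautological line bundle of the $j$th factor, and put $x_j=c_1(L_j)$. Then
$$\mathrm H^*(X_n)=\mathbb Z[x_1,\dots,x_n]/(x_1^{d_1+1},\dots,x_n^{d_n+1}).$$
Choose $y_n\in X_n$ so that, for each $m$, the images in $X_m$ of the points $y_n$, $n\ge m$, are dense.

\subsection{The construction of $A$}
Let $E_0=\Comp$. With $\pi:X_n\to X_{n-1}$ the projection, set
$$E_n=\pi^*E_{n-1}\oplus\big((E_{n-1})_{y_{n-1}}\otimes(L_n\oplus L_n)\big).$$
Thus $E_n$ has rank $r_n=3^n$, and, with $\theta$ the trivial line bundle,
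$$E_n\cong\theta\oplus L_1^{\oplus m_1}\oplus\dots\oplus L_n^{\oplus m_n},\qquad m_j=2\cdot3^{j-1}.$$
Let $A_n$ be the C*-algebra of continuous sections of $\operatorname{End}(E_n)$. Embed $A_{n-1}$ in $A_n$ by $f\mapsto\pi^*f\oplus(f(y_{n-1})\otimes1)$, and let $A=\varinjlim A_n$.

By the choice of the $y_n$, a nonzero element of $A_m$ vanishes nowhere on $X_n$ when $n$ is large, so $A$ is simple. If $f\in A_m$, then the normalized trace of its image in $A_n$ is a function on $X_n$ which is within $3^{m-n}\norm f$ of a constant. So $A$ has a unique tracial state.

\section{Generators of $A$}

\subsection{The number of generators}

\begin{lem}\label{limit}
Let $B=\overline{\bigcup B_n}$ be a unital inductive limit, and fix $\ell,\rho\in\mathbb N$. Suppose that, for all large $n$ and all self-adjoint $g_1,\dots,g_\ell\in B_n$, the algebra $\Cs(1,g_1,\dots,g_\ell)$ has a unital representation of dimension $\rho$. Then this also holds for all self-adjoint $g_1,\dots,g_\ell\in B$.
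\end{lem}

\begin{proof}
Choose tuples $g^{(n)}\to g$ in $B_n$, and representations $\pi_n$ as in the hypothesis. Along a subsequence, $\pi_n(g^{(n)})$ converges to a tuple $h$ in $\Mat_\rho$. Then $\norm{P(h)}\le\norm{P(g)}$ for every noncommutative polynomial $P$, so $g\mapsto h$ extends to a representation.
\end{proof}

\begin{thm}\label{finite}
Let $2\le k<\infty$, and take $d_j=(k-2)m_j$. Then $\gen(A)=k$.
\end{thm}

\begin{proof}
We have $\dim X_n=2(k-2)(r_n-1)$. By \cite[Theorem 4.17]{Th2}, a unital $r$-homogeneous C*-algebra with spectrum $X$, $r\ge2$, has generator rank
\begin{equation}\label{gr}
\left\lceil\frac{\dim X+1}{2r-2}\right\rceil .
\end{equation}
For $A_n$ this is $k-1$, and so the generating $k$-tuples of self-adjoint elements are dense in $A_n$ \cite{Th1}. Hence, for $y\in A$ and $\eps>0$, the self-adjoint $k$-tuples $g$ in $A$ with $\operatorname{dist}(y,\Cs(g))<\eps$ form a dense open set. By Baire's theorem, $\gen(A)\le k$. As $A$ is not commutative, this settles the case $k=2$.

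Let $\ell=k-1\ge2$, and let $g_1,\dots,g_\ell\in A_n$ be self-adjoint. Their compressions to maps $\Lambda\to\Lambda^\perp$ form a section of $\operatorname{Hom}(\Lambda,\Lambda^\perp)^{\oplus\ell}$ over $\mathbb P(E_n)$. In \eqref{pb},
$$P(t)=tR(t),\qquad R(t)=\prod_{j=1}^n(t-x_j)^{m_j}.$$
Since $\Lambda^*\otimes E_n=\operatorname{Hom}(\Lambda,\Lambda^\perp)\oplus\theta$, the top Chern class of $\operatorname{Hom}(\Lambda,\Lambda^\perp)$ is $c_{r_n-1}(\Lambda^*\otimes E_n)=\pm P'(t)$.

Compute first in the polynomial ring $\mathbb Z[x_1,\dots,x_n,t]$. There $P'$ is divisible by $\prod_j(t-x_j)^{m_j-1}$, and $\ell(m_j-1)\ge m_j$, so $(P')^\ell=RS$ for some polynomial $S$. Since $P'(0)=R(0)$, we get $S(0)=R(0)^{\ell-1}$. Therefore, modulo $P$,
$$P'(t)^\ell=R(0)^{\ell-1}R(t)=\pm x_1^{d_1}\cdots x_n^{d_n}R(t).$$
This is nonzero in $\mathrm H^*(\mathbb P(E_n))$, because $R$ is monic of degree $r_n-1$.

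So the section has a zero. That is, $g_1,\dots,g_\ell$ have a common eigenvector in some fibre, and $\Cs(1,g_1,\dots,g_\ell)$ has a character. By Lemma \ref{limit}, the same holds for any $\ell$ self-adjoint elements of $A$. Since $A$ has no character, $\gen(A)>\ell$.
\end{proof}

The dimensions used are the least possible: by \eqref{gr}, any such system with $\dim X_n<2(k-2)(r_n-1)$ for all $n$ has $\gen(A)\le k-1$.

\begin{thm}\label{infinite}
Take $d_j=r_j^{\,j}$. Then, for every $s\ge1$, every finitely generated unital sub-C*-algebra of $A^{\otimes s}$ has a finite-dimensional representation. In particular, $\gen(A^{\otimes s})=\infty$.
\end{thm}

\begin{proof}
Fix $\ell$, choose $l\ge2s$ with $r_l\ge\ell$, and put $\rho=r_l^s$. For $n>l$, the algebra $A_n^{\otimes s}$ consists of the endomorphisms of the external tensor power $E_n^{\boxtimes s}$ over $X_n^s$. Restrict to the subspace on which the first $l$ coordinates of each copy of $X_n$ are fixed. There the subbundle $F=E_l^{\boxtimes s}$ is trivial, of rank $\rho$. Its complement $F^\perp$ is a sum of line bundles whose Chern classes are nonempty sums of the variables $x_j^{(i)}$, where $l<j\le n$ and $i$ labels the copy of $X_n$. For at most $r_j^s$ of these line bundles is $j$ the largest lower index which occurs.

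The top Chern class of $\operatorname{Hom}(F,F^\perp)^{\oplus\ell}$ is the $\ell\rho$-th power of the product of these sums, a polynomial with nonnegative coefficients. Picking from each factor a variable of largest lower index, we get a monomial in which $x_j^{(i)}$ has exponent at most $\ell\rho r_j^s\le r_j^{2s+1}\le d_j$. So the class is nonzero. Thus any $\ell$ self-adjoint elements of $A_n^{\otimes s}$ leave some fibre of $F$ invariant, and Lemma \ref{limit} applies. The simple infinite-dimensional algebra $A^{\otimes s}$ itself has no finite-dimensional representation.
\end{proof}

\subsection{Stable rank and real rank of $A$}

\begin{prop}\label{ranks}
For $k=3$, the algebra of Theorem \ref{finite} has stable rank two and real rank one.
\end{prop}

\begin{proof}
Here $\dim X_n=2r_n-2$. By \cite{Nis} and \cite{BE} (see the proof of \cite[Theorem 10]{Vil}), for $n\ge1$,
$$\mathrm{tsr}(A_n)=\lceil(r_n-1)/r_n\rceil+1=2,\qquad \mathrm{rr}(A_n)=\lceil(2r_n-2)/(2r_n-1)\rceil=1.$$
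These upper bounds pass to the limit. Since $A$ is nuclear and not singly generated, the lower bounds follow from Theorems \ref{B} and \ref{C}, whose proofs do not use this section.
\end{proof}

\section{Real rank zero}

Write $\tilde A$ for $A$ with a new unit adjoined, $\her(h)=\overline{hAh}$, and $\precsim$ for Cuntz subequivalence. Real rank zero passes to hereditary subalgebras, quotients, products, and unitizations. It gives approximate units of projections and the lifting of projections from quotients \cite{BP}, and the refinement property for the Murray--von Neumann semigroup \cite{AP}. We also use the following facts about an algebra $A$ of real rank zero.
\begin{enumerate}
\item[(R1)] For $x\in A$ and $\eps>0$, there is a projection $e\in\her((x^*x-\eps^2)_+)$ with $\norm{x(1-e)}\le2\eps$; take $e$ from an approximate unit. Then $ex^*xe\ge\eps^2e$, so $xe$ has a polar decomposition in $A$, with initial projection $e$.
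\item[(R2)] If $A$ is unital and has no representation of dimension less than $n$, then $A$ contains unitally a finite-dimensional algebra $D$ whose simple summands all have size at least $n$ \cite{PR}. For $m\le n$, taking rank $\lfloor n'/m\rfloor$ in a summand of size $n'$ gives a projection $f\in D$ with $m[f]\le[1]\le2m[f]$ in $D$.
\item[(R3)] If $A$ is separable and subhomogeneous, then it is AF \cite{BrE}. The generators of a separable AF algebra are dense \cite{Th1}.
\end{enumerate}

Call a C*-algebra \emph{locally $k$-generated} if each finite subset lies arbitrarily close to a sub-C*-algebra generated by $k$ self-adjoint elements. The next lemma is a version of a familiar matrix device (cf.\ \cite{OZ}).

\begin{lem}\label{matrix}
If $B$ is locally $k$-generated, then $\Mat_k(B)$ is locally $2$-generated.
\end{lem}

\begin{proof}
Let the entries of a finite subset be close to $\Cs(g_1,\dots,g_k)$, with $g_i=g_i^*$. After cutting down by an approximate unit, we may assume that $hg_i=g_i$ for some positive contraction $h$. Put
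$$s=e_{11}\otimes h,\qquad t=\sum_ie_{ii}\otimes g_i+\sum_{i<k}(e_{i,i+1}+e_{i+1,i})\otimes h.$$
Suppose that $\Cs(s,t)$ contains $e_{ii}\otimes h$ and, if $i>1$, also $e_{i-1,i}\otimes h^2$. Compressing $t$ gives $e_{ii}\otimes g_i$. Then $t(e_{ii}\otimes h)$ gives $e_{i+1,i}\otimes h^2$, and hence $e_{i+1,i+1}\otimes h$. By induction, $\Cs(s,t)=\Mat_k(\Cs(h,g_1,\dots,g_k))$.
\end{proof}

With $g_i=0$, this proof also shows that $\gen(\mathrm C_0(0,1]\otimes\Mat_k)\le2$.

\subsection{Storing small elements}
Let $I_n(A)$ be the intersection of the kernels of the irreducible representations of $A$ of dimension less than $n$.

\begin{lem}\label{ideal}
Let $A$ be separable of real rank zero, and let $I=I_n(A)$.
\begin{enumerate}
\item Some sub-C*-algebra generated by two self-adjoint elements maps onto $A/I$.
\item Given a projection $p_0\in I$ and a finite set $Y\subseteq I$, there is a projection $p\in I$ with $p\ge p_0$, such that $pyp$ is as close to $y$ as we wish for $y\in Y$, and $pAp$ has no representation of dimension less than $n$.
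\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from (R3). For (2), choose a projection $p_1\ge p_0$ in $I$ which is almost a unit for $Y$. Let $J$ be the ideal it generates, and let $p_1\le p_2\le\cdots$ be an approximate unit of projections for $J$. The spectrum of $J$ is compact, and it is covered by the increasing open sets $\{\pi:\operatorname{rank}\pi(p_j)\ge n\}$. Take $p=p_j$ with $j$ large.
\end{proof}

\begin{prop}\label{store}
Let $A$ be separable of real rank zero, let $z_1,\dots,z_K\in A$, and let $\eps>0$. Suppose that
$$2Km\Big[\Big(\sum z_i^*z_i-\eps^2\Big)_+\Big]\le m[h]$$
in the Cuntz semigroup, for some $m\ge1$ and $h\in A_+$. Then the $z_i$ lie within $3\eps$ of a sub-C*-algebra generated by $11$ self-adjoint elements.
\end{prop}

\begin{proof}
Put $N=2Km$ and $n=2Nm$. By (R1), there is a projection $e$ with $N[e]\le m[h]$ and $\norm{z_i(1-e)}\le2\eps$. By Lemma \ref{ideal}(1), we can write $z_ie=b_ie+z_i'e$, where the $b_i$ lie in an algebra with two self-adjoint generators and $z'_i\in I=I_n(A)$. The $z_i'e$ are approximated by $z_i'e'$ for a projection $e'\le e$ in $I$. There is an $m\times N$ matrix $W$ over $I$ with $W^*W=1_N\otimes e'$. Apply Lemma \ref{ideal}(2) to $e'$, the $z_i'e'$, and the entries of $W$. We get $p\ge e'$ with $N[e']\le m[p]$ and $pz'_ie'$ close to $z_i'e'$.

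We have used three self-adjoint elements, counting $e$. Passing to $pAp$, it remains to prove the following. \emph{If $A$ is unital with no representation of dimension less than $n$, and $N[e]\le m[1]$, then any $z_1,\dots,z_K\in Ae$ lie in an algebra with $8$ self-adjoint generators.}

Take $D$ as in (R2), and projections $f,f'\in D$ with $m[f]\le[1]\le2m[f]$ and $2Nm[f']\le[1]$ in $D$, and with $f'$ full. Any $m$ elements $w_l\in fA$ lie in the algebra generated by $D$ and one more element, namely $\sum d_lw_l$, where $d_l\in D$ and $d_l^*d_{l'}=\delta_{ll'}f$. The same is true of any $2Nm$ elements of $f'A$.

By refinement, there are classes $x_{ij}$, for $i\le N$ and $j\le m$, with $\sum_jx_{ij}=[e]$ and $\sum_ix_{ij}\le[1]$. As $f'$ is full, $x_{ij}$ is a finite sum $\sum_lx_{ijl}$ with $x_{ijl}\le[f']$. Take a common refinement of the $N$ resulting decompositions of $[e]$. This gives \emph{commuting} projections $e_{ijl}$ of class $x_{ijl}$, with $\sum_{j,l}e_{ijl}=e$ for each $i$. In the same way, there are commuting projections $q_{ijl}$ of class $x_{ijl}$, with $\sum_{i,l}q_{ijl}\le1$ for each $j$.

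Choose partial isometries $s_{ijl}$ and $t_{ijl}$ from $e_{ijl}$ and $q_{ijl}$ onto a common subprojection of $f'$. They are recovered from the $2Nm$ elements $\sum_ls_{ijl}$ and $\sum_lt_{ijl}$ of $f'A$ by multiplying on the right by $e_{ijl}$ and $q_{ijl}$. So they all lie in an algebra $B\supseteq D$ with $6$ self-adjoint generators: one for each commuting family, two for $D$, and two for the additional element. The $m\times N$ matrix $V$ over $B$ with entries $V_{ji}=\sum_lt_{ijl}^*s_{ijl}$ satisfies $V^*V=1_N\otimes e$.

Finally, write $1=\sum_{l=1}^{2m}c_l^*c_l$ with $c_l\in fD$. Let $Z$ be the row formed by the $N$ elements $c_lz_i\in fAe$. The row $ZV^*$ consists of $m$ elements of $fA$, so it is captured by adjoining one element to $B$. Since $Z=(ZV^*)V$, the resulting algebra contains the $z_i$.
\end{proof}

The following lemma is the only place where (T) is needed.

\begin{lem}\label{compare}
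Let $A$ satisfy \textup{(T)}, and let $h\in A$ be strictly positive. If $\tau(\sum_{i=1}^Kz_i^*z_i)\le\eps^2/4K$ for every tracial state $\tau$, then $2Km[(\sum z_i^*z_i-2\eps^2)_+]\le m[h]$ for some $m\ge1$.
\end{lem}

\begin{proof}
Let $x=(\sum z_i^*z_i-\eps^2)_+$. A functional $\lambda$ on the Cuntz semigroup with $\lambda([h])<\infty$ comes from a bounded $2$-quasitrace \cite{ERS}, and so from a trace. Hence $4K\lambda([x])\le\lambda([h])$ for every functional $\lambda$. By \cite[Proposition 2.2.6]{Rob}, if $\lambda(s)\le\lambda(t)$ for all $\lambda$, and $s'\ll s$, then $m's'\le mt$ for some $m,m'\ge1$ with $m'>m/2$. Take $s=4K[x]$, $s'=4K[(x-\eps^2)_+]$, and $t=[h]$.
\end{proof}

\subsection{Approximation in trace}

\begin{prop}\label{tracial}
For every $K$ and $\delta>0$, there is $n$ with the following property. Let $A$ be separable and unital, of real rank zero, with no representation of dimension less than $n$, and let $y_1,\dots,y_K\in A$ have norm at most $2$. Then there are $b_1,\dots,b_K$, in a sub-C*-algebra generated by $6$ self-adjoint elements, such that $\tau(|y_i-b_i|^2)\le\delta$ for all $i$ and all $\tau\in\mathrm T(A)$.
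\end{prop}

Suppose that $A_n$ is a counterexample for each $n$; in particular $\mathrm T(A_n)\ne\varnothing$. Fix a free ultrafilter $\omega$. Let $\M$ be the quotient of $\prod A_n$ by the ideal of sequences with $\lim_\omega\sup_{\tau\in\mathrm T(A_n)}\tau(x_n^*x_n)=0$. It has real rank zero. Let $X$ be the set of traces $\lim_\omega\tau_n$ on $\M$, where $\tau_n\in\mathrm T(A_n)$, and put
$$\mu(x)=\sup_{\tau\in X}|\tau(x)|.$$
In the next three lemmas, statements about $\tau$ are meant for all $\tau\in X$. We use the usual diagonal argument: countably many conditions $\mu(P(x))=0$, with $P$ a $*$-polynomial over $\M$, are satisfied by a tuple of contractions $x$ if any finitely many can be satisfied to within any error.

\begin{lem}\label{basic}
Let $e,f\in\M$ be projections.
\begin{enumerate}
\item If $\tau(e)\le\tau(f)$, then $e\precsim f$.
\item For finite $Y\subseteq\M$, there is $s=s^*$ with $s^2=e$ and $\tau(sy)=0$ for $y\in Y$.
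\end{enumerate}
\end{lem}

\begin{proof}
(1) After lifting, it is enough to prove the following. If $e,f\in A_n$ are projections with $\tau(e)\le\tau(f)+\gamma$ on $\mathrm T(A_n)$, where $\gamma>0$, then there is $e'\le e$ with $e'\precsim f$ and $\tau(e-e')<2\gamma$ on $\mathrm T(A_n)$.

Let $(x_j)$ run through a countable dense subset of $A_n$, with each term repeated infinitely often. Put $e_0=e$ and $f_0=f$. Apply (R1) to $f_{j-1}x_je_{j-1}$, and remove from $e_{j-1}$ and $f_{j-1}$ the initial and final projections of the resulting partial isometry. This gives $e_j\le e_{j-1}$ and $f_j\le f_{j-1}$ with $e-e_j\sim f-f_j$ and $\norm{f_jx_je_j}\le1/j$.

For a trace $\tau$, the strong limits $e_\infty,f_\infty$ in $\pi_\tau(A_n)''$ satisfy $f_\infty\pi_\tau(A_n)e_\infty=0$. So some central projection $z$ dominates $e_\infty$ and is orthogonal to $f_\infty$. Hence
$$\tau(e_\infty)=\tau(z(e_\infty-f_\infty))=\tau(z(e-f))\le\gamma.$$
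By Dini's theorem, $\tau(e_j)<2\gamma$ on $\mathrm T(A_n)$ for large $j$.

(2) By (R2), $A_n$ contains a projection $g$ with $n[g]\le[1]\le2n[g]$. By refinement, the class of any projection of $A_n$ has the form $\sum k_\alpha[c_\alpha]$, where the $k_\alpha\ge0$ are integers and the $c_\alpha$ are orthogonal subprojections of $g$. So the projection is the sum of two equivalent projections and a remainder of trace at most $1/n$. It follows that every projection of $\M$ is the sum of two projections with the same traces.

We may assume that $Y$ is self-adjoint elementwise. Approximate $eye$ by an element with finite spectrum, and repeat in the resulting corners with the other elements of $Y$. This gives a partition $e=\sum q_j$ such that each $q_jyq_j$ is within $\eps$ of a scalar multiple of $q_j$. Halve $q_j=q_j'+q_j''$, and put $s=\sum(q'_j-q''_j)$. Then $\mu(sy)\le\eps$, and the diagonal argument applies.
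\end{proof}

\begin{lem}\label{patch}
Given $N$ and $\theta_0\in(0,1)$, there are arbitrarily small $\eta>0$ with the following property. For any contractions $x_1,\dots,x_N\in\M$, there is a projection $p$ with
$$\tau(p)=\eta,\qquad\tau(px_i)=\eta\tau(x_i),\qquad\tau(|px_ip|)\le10\eta\max\{\mu(x_i),\theta_0\}^{1/2}.$$
\end{lem}

\begin{proof}
Put $\theta_i=\max\{\mu(x_i),\theta_0\}$. By taking real and imaginary parts and using the Cauchy--Schwarz inequality, it is enough to treat self-adjoint $x_i$, and to obtain $\tau((px_ip)^2)\le21\eta\theta_i$ in place of the last condition.

We start from $r=1$ and halve repeatedly. Suppose that $r$ is a projection with constant trace $\rho>0$ and with $\tau(rx_i)=\rho\tau(x_i)$. Write
$$\tau_r=\tau/\rho,\qquad y_i=rx_ir,\qquad\nu_i(r)=\tau_r(y_i^2),\qquad Y=\{1,y_i,y_i^2:i\le N\}.$$
Let $s=s^*$ satisfy $s^2=r$ and $\tau(sy)=0$ for $y\in Y$. Then $r'=(r+s)/2$ satisfies the same conditions as $r$, with $\rho/2$ in place of $\rho$. Expanding $\tau(r'y_ir'y_i)$ gives
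\begin{equation}\label{energy}
\nu_i(r')=\nu_i(r)-\tfrac14\tau_r\big((y_i-sy_is)^2\big).
\end{equation}
So no $\nu_i$ increases. Fix $i$, and drop it from the notation. If $\theta>1/4$, then $\nu\le21\theta$ already. Otherwise, we claim that $s$ can be chosen so that
\begin{equation}\label{decay}
\nu(r')-20\theta\le(1-\theta^3/4)(\nu(r)-20\theta).
\end{equation}

Choose a self-adjoint contraction $\tilde y\in r\M r$ with finite spectrum and $\norm{\tilde y-y}\le\theta$. Let $f$ and $e$ be its spectral projections in $r\M r$ for $[-1,4\theta]$ and $[8\theta,\infty)$. Since $|\tau_r(\tilde y)|\le2\theta$, we have $2\theta\ge4\theta(1-\tau_r(f))-\tau_r(f)$, and so $\tau_r(f)\ge\theta$. Also,
$$\nu(r)\le\tau_r(|\tilde y|)+2\theta\le2\tau_r(\tilde y_+)+4\theta\le2\tau_r(e)+20\theta.$$
By repeated halving, there is $e_0\le e$ with $\tau(e_0)=\kappa\tau(e)$ for a constant $\kappa\in(\theta/2,\theta]$. By Lemma \ref{basic}(1), there is $v$ with $v^*v=e_0$ and $f_0:=vv^*\le f$. By Lemma \ref{basic}(2), there are self-adjoint $\sigma,\sigma'$ with $\sigma^2=e_0$ and $\sigma'^2=r-e_0-f_0$, such that $\tau$ vanishes on $\sigma Yv$, $\sigma v^*Y$, and $\sigma'Y$.

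Then $s=v\sigma+\sigma v^*+\sigma'$ is admissible, and $se_0s=f_0$. Since $eye\ge7\theta e$ and $fyf\le5\theta f$, we get $\tau_r((y-sys)e_0)\ge2\theta\tau_r(e_0)$. Hence
$$\tau_r((y-sys)^2)\ge4\theta^2\tau_r(e_0)\ge\theta^3(\nu(r)-20\theta),$$
and \eqref{decay} follows from \eqref{energy}.

Take any $T$ with $(1-\theta_0^3/4)^T\le\theta_0$, and devote $T$ steps to each $i$. The final projection $p$ has trace $\eta=2^{-NT}$, and $\nu_i(p)\le21\theta_i$.
\end{proof}

\begin{lem}\label{free}
For any unitaries $u_1,\dots,u_L\in\M$, there are unitaries $a,b\in\M$ such that every nontrivial reduced word in the elements $g_i=a^iba^{-i}u_i$ has trace zero.
\end{lem}

\begin{proof}
Consider the free group on the letters $u_1,\dots,u_L,a,b$. Call a word \emph{essential} if it is nontrivial after the letters $u_i$ are deleted. Every nontrivial word in the $g_i$ is essential. For given unitaries $a,b$, let $\Delta_j$ be the maximum of $\mu(w)$ over the essential words of length at most $j$, with $\Delta_0=0$. By the diagonal argument, it is enough to make $\Delta_\ell$ arbitrarily small for each fixed $\ell$.

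Fix $\theta_0$. Let $N$ be the number of words of length at most $\ell$, and take $\eta<1/2\ell$ from Lemma \ref{patch}. A \emph{step} consists of applying that lemma to the current values of all these words, and replacing $a$ by $(1-2p)a$, or $b$ by $(1-2p)b$.

Let $w$ be essential and cyclically reduced, of length $j\le\ell$. Suppose that the letter being changed and its inverse occur $n$ times in all in $w$. The step inserts $1-2p$ at $n$ positions of $w$, and these are cyclically distinct because $w$ is cyclically reduced. Expand the new value $w'$. The terms with at most one $p$ have total trace $(1-2n\eta)\tau(w)$. Every other term has trace $(-2)^k\tau(pw_1pw_2\cdots pw_k)$, where $k\ge2$ and $w_1\cdots w_k$ is a decomposition of a cyclic permutation of $w$ into nonempty words. Some $w_i$ is essential, and its length is less than $j$. Therefore
$$\mu(w')\le(1-2n\eta)\mu(w)+10\cdot3^\ell\eta\max\{\Delta_{j-1},\theta_0\}^{1/2}.$$

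Now change $a$ and $b$ alternately, infinitely often. For at least one of the two letters we have $n\ge1$. So, along this sequence of steps,
$$\limsup\Delta_j\le C_\ell\max\{\limsup\Delta_{j-1},\theta_0\}^{1/2}\qquad(j\le\ell),$$
where $C_\ell$ depends only on $\ell$. By induction on $j$, the number $\limsup\Delta_\ell$ tends to $0$ with $\theta_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tracial}]
The counterexamples define $y_1,\dots,y_K\in\M$. These are linear combinations of unitaries $u_1,\dots,u_L$, with $L\ge2$. With $g_i$ as in Lemma \ref{free}, every $\tau\in X$ induces the canonical trace on the group algebra $\Comp[\mathbb F_L]$ spanned by the words in the $g_i$.

By \cite[Theorem 1.2]{OAI}, every $\mathrm{II}_1$ factor with separable predual, and in particular the free group factor $\mathrm L(\mathbb F_L)$, is generated by one operator. So, by Kaplansky's density theorem, there are $c\in\Comp[\mathbb F_L]$ and $*$-polynomials $P_i$ for which $\norm{g_i-P_i(c)}_2$ is as small as we wish. This estimate is the same for all $\tau\in X$.

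Since $u_i=a^ib^*a^{-i}g_i$ and $1=a^*a$, there are $b_i$ in the $*$-algebra generated by $a,b,c$ with $\mu(|y_i-b_i|^2)<\delta$. Lifting $a,b,c$ to $\prod A_n$ contradicts the choice of the $A_n$.
\end{proof}

\begin{prop}\label{local}
A separable C*-algebra $A$ of real rank zero satisfying \textup{(T)} is locally $19$-generated.
\end{prop}

\begin{proof}
Let $y_1,\dots,y_K$ be contractions, and let $\eps>0$. Take $n$ from Proposition \ref{tracial}, with $\delta=\eps^2/4K^2$. By Lemma \ref{ideal}, each $y_i$ is within $\eps$ of $b_i+y_i'$. Here the $b_i$ lie in an algebra with two self-adjoint generators, and the $y'_i$ have norm at most $2$ and lie in a corner $pAp$ with no representation of dimension less than $n$. Apply Proposition \ref{tracial} to the $y'_i$ in $pAp$, and then Lemma \ref{compare} and Proposition \ref{store} to the errors. The $y_i$ are then within $6\eps$ of an algebra with $2+6+11$ self-adjoint generators.
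\end{proof}

\subsection{Proof of Theorem \ref{B}}
Put $B=\tilde A$. Let $a,b\in B$ be self-adjoint, let $y\in B$, and let $\eps>0$. We show that $a$ and $b$ can be moved by less than $\eps$, among self-adjoint elements, so that $\operatorname{dist}(y,\Cs(1,a,b))<\eps$. By Baire's theorem, it then follows that $\Cs(1,a,b)=B$ for a dense set of pairs. Subtracting the scalar parts gives a dense set of generating pairs for $A$.

After a first perturbation, there is a partition of unity $1=\sum p_i$ by projections, such that $ap_i$ and $p_ibp_i$ are scalar multiples of $p_i$. Let $\mathcal Q$ be the set of projections which lie under some $p_i$ and are sums of $19$ equivalent orthogonal projections. Each $q\in\mathcal Q$ belongs to $A$. By Proposition \ref{local} and Lemma \ref{matrix}, $qBq$ is locally $2$-generated.

Call an ideal $J$ \emph{good} if the desired perturbation exists for the images of $a,b,y$ in $B/J$. By Lemma \ref{ideal}(2) and (R2), the ideal generated by $\mathcal Q$ contains each $I_{19}(p_iBp_i)$. The quotient by it is therefore subhomogeneous, and so this ideal is good by (R3). Hence some ideal generated by finitely many elements of $\mathcal Q$ is good. We remove these generators one at a time, passing to a quotient each time. It is thus enough to prove the following.

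\smallskip
\emph{Let $B$ be unital of real rank zero. Let $q$ be a projection such that $aq=\lambda q$, $qbq=\lambda'q$, and $qBq$ is locally $2$-generated. If the ideal $J$ generated by $q$ is good, then so is $0$.}
\smallskip

The corner $(1-q)B(1-q)$ maps onto $B/J$. Lift the perturbations in $B/J$ to this corner, preserving their norms, and add them to $a$ and $b$. The conditions on $aq$ and $qbq$ persist, and now $\norm{y-P(a,b)-y'}<\eps$ for some polynomial $P$ and some $y'\in J$. It remains to show that an arbitrarily small further perturbation brings $\Cs(1,a,b)$ arbitrarily close to $y'$.

Perturb $(1-q)a$ to have finite spectrum, with spectral projections $e_i$ summing to $1-q$. Choose projections $r_i\in e_iJe_i$ such that $r=q+\sum r_i$ is almost a unit for $y'$. By (R1), there is $r_{i0}\le r_i$ such that $qbr_{i0}$ is bounded below on $r_{i0}$ and $qb(r_i-r_{i0})$ is very small. By refinement, $r_i-r_{i0}=\sum_{l\ge1}r_{il}$ with $r_{il}\precsim q$.

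Perturb $qb(1-q)$ and its adjoint so that $qbr_{il}$, for $l\ge1$, is a small nonzero multiple of a partial isometry from $r_{il}$ into $q$. Perturb $(1-q)a$ so that $q$ and all the $r_{il}$ become spectral projections of $a$. Then $\Cs(1,a,b)$ contains a partial isometry from each $r_{il}$, $l\ge0$, into $q$. So $rBr\subseteq\Cs(1,a,b,qBq)$.

Consequently $y'$ is close to $\Cs(1,a,b,s,t)$ for some self-adjoint $s,t\in qBq$. For small $\eta>0$, the projection $q$ is spectral for $a+\eta s$. Hence $\Cs(1,a+\eta s,b+\eta t)$ contains $q$, then $s$ and $t$, and then $a$ and $b$. \qed

\section{Stable rank one}

Elementary C*-algebras are covered by (R3). So throughout this section, $A$ is simple, separable, non-elementary, and of stable rank one. Its nonzero hereditary subalgebras have the same properties. Each of them contains a positive element with spectrum $[0,1]$ and, for every $m$, a nonzero quotient of $\mathrm C_0(0,1]\otimes\Mat_m$. Any finitely many nonzero positive elements have a common nonzero Cuntz lower bound. By separability, there are therefore nonzero $h_n\in A_+$ such that every nonzero $h\in A_+$ satisfies $h_n\precsim h$ for all large $n$. We use freely that $x\precsim h$ implies $(x-\eps)_+=c^*c$ for some $c\in\overline{hA}$.

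\subsection{Real rank zero modulo Cuntz-null sequences}

\begin{lem}\label{scatter}
Let $0\ne h\in A_+$, and let $a\in\tilde A$ be self-adjoint with nonzero scalar part. Then there are self-adjoint $a'\in a+A$, arbitrarily close to $a$, such that $a'^2+c^*c$ is invertible for some $c\in\overline{hA}$.
\end{lem}

\begin{proof}
As $h$ is full and $a$ is invertible modulo $A$, there is a column $c$ with $N$ entries in $\overline{hA}$ such that $a^2+c^*c$ is invertible. It is enough to show that, if $N\ge2$, an arbitrarily small perturbation of $a$ allows $N$ to be reduced by one.

The element $a+ic^*c$ and its adjoint are bounded below, so $R=(a+ic^*c)^{-1}$ exists. Let $F=\her(h)+\Comp1$, which has stable rank one. Since $R^*-R=2iR^*c^*cR=2iRc^*cR^*$, the matrix
$$U=1-2icRc^*\in\Mat_N(F)$$
is unitary. (It is the scattering matrix of the pair $a,c$.)

Perturb the first entry of the last column of $U$ to an invertible element, and normalize this column to be an isometry again. Its first entry remains invertible. Two close isometries differ by a unitary close to $1$. So there is a unitary $V\in\Mat_N(F)$, as close to $1$ as we wish, for which $(UV)_{1N}$ is invertible. Write $V=(i-S)(i+S)^{-1}$, with $S\in\Mat_N(F)$ self-adjoint and small. Put $a'=a+c^*Sc$, and let $c'$ consist of the first $N-1$ entries of $(i+S)c$.

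Suppose that $a'\xi=0$ and $c'\xi=0$ in some unital representation of $\tilde A$. Then $\xi=Rc^*(i-S)c\xi$, and so
$$U(i-S)c\xi=(i-S)c\xi-2ic\xi=-(i+S)c\xi.$$
That is, $UV\zeta=-\zeta$ for $\zeta=(i+S)c\xi$. The first $N-1$ entries of $\zeta$ vanish, so $(UV)_{1N}\zeta_N=0$, and $\zeta=0$. Hence $c\xi=0$, then $a\xi=0$, and then $\xi=0$. Thus $a'^2+c'^*c'$ has no kernel in any representation, and so it is invertible.
\end{proof}

A sequence $(x_n)\in\ell^\infty(A)$ is \emph{Cuntz-null} if, for each $\eps>0$ and each nonzero $h\in A_+$, one has $(x_n^*x_n-\eps)_+\precsim h$ for all large $n$. These sequences form a closed ideal $\mathcal N$ \cite{FL}. Put $Q=\ell^\infty(A)/\mathcal N$, and map $A$ into $Q$ by constant sequences.

\begin{prop}\label{Q}
The C*-algebra $Q$ has real rank zero.
\end{prop}

\begin{proof}
Let $(x_n)\in\ell^\infty(A)$ be self-adjoint, and let $0<\eps<|\lambda|$ with $\lambda$ real. Apply Lemma \ref{scatter} to $x_n-\lambda$ and $h_n$, to get $a_n$ within $\eps$ of $x_n-\lambda$, and $c_n$. Choose $\delta_n\in(0,\eps)$ with $a_n^2+c_n^*c_n\ge2\delta_n^2$. If $f\ge0$ is supported in $[-\delta_n,\delta_n]$, then $f(a_n)c_n^*c_nf(a_n)\ge\delta_n^2f(a_n)^2$, so $f(a_n)\precsim h_n$.

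Let $\psi_n$ be the odd function which is linear on $[0,\delta_n]$, equal to $\eps$ on $[\delta_n,\eps]$, and the identity on $[\eps,\infty)$. Then $(\eps^2-\psi_n(a_n)^2)_+\precsim h_n$. So $(\psi_n(a_n))$ defines an invertible self-adjoint element of $\tilde Q$ within $2\eps$ of $(x_n)-\lambda$.
\end{proof}

Choose a separable subalgebra of $Q$ of real rank zero containing the image of $A$. Let $Q_0$ be its hereditary subalgebra generated by that image.

\begin{prop}\label{local1}
If $A$ satisfies \textup{(T)}, then it is locally $23$-generated.
\end{prop}

\begin{proof}
Let $y_1,\dots,y_K\in A$ have norm one, and let $\eps>0$. Choose a projection $p\in Q_0$ with $\norm{y_i-py_ip}$ very small. An irreducible representation $\pi$ of $Q_0$ is faithful on $A$, and $\pi(A)$ contains no nonzero compact operator. So $\pi(y_1)$ is at distance one from the compact operators, and $\pi(p)$ has infinite rank.

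Thus Proposition \ref{tracial} applies to $pQ_0p$. It gives a self-adjoint $6$-tuple $c$, and polynomials $P_i$ without constant term, such that $\sigma(\sum|y_i-P_i(c)|^2)<\eps^2/4K$ for every trace $\sigma$ on $Q$ of norm at most one. Lift $c$ to a bounded sequence $(c_n)$ of self-adjoint tuples. Any ultralimit of tracial states of $A$ vanishes on $\mathcal N$, since for each $m$ there are $m$ orthogonal equivalent nonzero elements in $A_+$. Hence, for some $n$, the elements $z_i=y_i-P_i(c_n)\in A$ satisfy the hypothesis of Lemma \ref{compare}.

The conclusion of that lemma passes from $A$ to $Q_0$, where Proposition \ref{store} applies. Lifting again, we get self-adjoint $11$-tuples $c'_n$ in $A$, polynomials $P'_i$, and sequences $(\nu_{i,n})_n\in\mathcal N$ with
$$\norm{z_i-P_i'(c_n')-\nu_{i,n}}<5\eps.$$

Let $\phi:\mathrm C_0(0,1]\otimes\Mat_K\to A$ be a nonzero homomorphism, and put $h=\phi(\iota\otimes e_{11})$, where $\iota(t)=t$. Fix $n$ so large that $w=\sum_i\nu_{i,n}\nu_{i,n}^*$ satisfies $(w-\eps^2)_+\precsim h$. Choose $x\in\overline{hA}$ with $x^*x=(w-2\eps^2)_+$, and put
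$$\zeta=\sum_i\phi(\iota\otimes e_{i1})x\nu_{i,n}.$$
The range of $\phi$, together with $x$ and $\zeta$, generates an algebra with $6$ self-adjoint generators. It contains $\phi(\iota\otimes e_{1i})\zeta=h^2x\nu_{i,n}$, hence $x\nu_{i,n}$, and hence $f(x^*x)\nu_{i,n}$ whenever $f(0)=0$. So it comes within $2\eps$ of each $\nu_{i,n}$. In all, we have used $6+11+6$ self-adjoint elements.
\end{proof}

\subsection{Spectral subalgebras}
Call $a\in A_+$ \emph{thin} if it is strictly positive and has the following property. For every nonzero $h\in A_+$ and every $\lambda>0$, one has $f(a)\precsim h$ for all continuous $f\ge0$ supported in a sufficiently small neighbourhood of $\lambda$.

\begin{lem}\label{thin}
The thin elements are dense in $A_+$.
\end{lem}

\begin{proof}
For $h\ne0$ and $\gamma>0$, consider the set of $a\in A_+$ such that, for each $\lambda\ge\gamma$, the element $(a-\lambda)^2+c^*c$ is invertible in $\tilde A$ for some $c\in\overline{hA}$. This set is open, by compactness. The strictly positive elements form a dense $G_\delta$ in $A_+$. So, by Baire's theorem and the first paragraph of the proof of Proposition \ref{Q}, it is enough to show that this set is dense. (One then intersects over $h=h_n$ and $\gamma=1/n$.)

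Take nonzero orthogonal positive elements $h',h''\in\her(h)$. In $Q_0$, approximate a given $a\in A_+$ by a positive element with finite spectrum. As $h'$ is full in $Q_0$, we can split the spectral projections by refinement and then separate the eigenvalues. So the approximant may be taken to be $a'=\sum\lambda_jq_j$, with distinct $\lambda_j>0$ and orthogonal projections $q_j=c_j^*c_j$, where $c_j\in\overline{h'Q_0}$. There is $\beta\in(0,\gamma^2)$ such that, for each $\lambda\ge\gamma$, one has $(a'-\lambda)^2+c^*c\ge\beta$ with $c$ one of the $c_j$ or $0$.

Lift $a'$ to positive elements $a_n$ close to $a$, and lift $c$ to $c_n\in\overline{h'A}$. The sequence $\nu_n=(\beta-(a_n-\lambda)^2-c_n^*c_n)_+$ is Cuntz-null. So, for large $n$, we have $(\nu_n-\beta/2)_+=d_n^*d_n$ with $d_n\in\overline{h''A}$, and then
$$(a_n-\lambda)^2+(c_n+d_n)^*(c_n+d_n)\ge\beta/2.$$
Apply this to a sufficiently fine finite net of values $\lambda$ in $[\gamma,\sup_n\norm{a_n}+1]$. Then $a_n$ belongs to the set for large $n$.
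\end{proof}

\begin{lem}\label{link}
Let $a$ be thin, and let $\lambda_0>0$. Let $k\in A_+$ be a contraction which acts as a unit on some nonzero positive element. Let $\chi:\mathbb R\to[0,1]$ be continuous, supported sufficiently near $\lambda_0$, and equal to $1$ on a closed interval $W$. Then, for every self-adjoint $b\in A$ and $\delta>0$, there is $x\in\overline{kA\chi(a)}$ with $\norm x\le\delta$ such that $b'=b+x+x^*$ satisfies
\begin{equation}\label{observe}
(a-\lambda)^2+k^2+b'k^2b'\ \text{ is invertible in $\tilde A$ for all $\lambda\in W$.}
\end{equation}
Moreover, \eqref{observe} is an open condition on $b'$.
\end{lem}

\begin{proof}
Openness follows from the compactness of $W$. Let $kc=c$ with $0\ne c\in A_+$. As $a$ is thin, $y=\chi(a)$ satisfies $2[y]\ll[c]$ when the support of $\chi$ is small enough. Choose $\eps\in(0,1)$ with $\sqrt\eps<\delta(1-\eps)$, and put
$$R=kby^2bk,\qquad e=(k-R-(1-\eps))_+\in\her(k).$$
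Since $k-(1-\eps)\le e+R$, we have
$$2[y]\ll[c]\le[(k-1+\eps)_+]\le[e]+[R]\le[e]+[y].$$
In the Cuntz semigroup of an algebra of stable rank one, $s+u\ll t+u$ implies $s\le t$ \cite[Theorem 4.3]{RW}. So $y\precsim e$, and there is $v\in\overline{eA}$ with $v^*v=2(y-1/2)_+$. Then $v^*(k-R)v\ge(1-\eps)v^*v$, whence $v^*kv\ge(1-\eps)v^*v$ and $v^*Rv\le\eps v^*v$.

Put $x=\delta v$. Suppose that, in some representation, $\xi$ is a unit vector with $k\xi=0$ and $a\xi=\lambda\xi$, where $\lambda\in W$. Then $y\xi=\xi$, $\norm{v\xi}=1$, and $v^*\xi=0$. Therefore
$$|\langle kb'\xi,v\xi\rangle|\ge\delta\langle kv\xi,v\xi\rangle-\norm{ybkv\xi}\ge\delta(1-\eps)-\sqrt\eps>0.$$
So the element in \eqref{observe} has no kernel in any representation.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Let $0\ne a\in A_+$, $b=b^*\in A$, $y\in A$, and $0<\eps<\norm a$. We move $a$ within $A_+$, and $b$ among self-adjoint elements, by at most a fixed multiple of $\eps$, so that $\operatorname{dist}(y,\Cs(a,b))<2\eps$. By Baire's theorem, the generating pairs are then dense in $A_+\times A_{\mathrm{sa}}$. If $A$ is unital, adding a scalar to one of two generators gives a pair which generates an ideal of codimension at most one, hence all of $A$. So in that case the generating pairs are dense in $A_{\mathrm{sa}}^2$.

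\subsubsection*{Making room}
Put $\lambda=\norm a-\eps$. By excision of a pure state \cite{AAP}, there are a nonzero hereditary subalgebra $H\subseteq\her((a-\lambda)_+)$ and a real number $\lambda'$ with $\norm{x(b-\lambda')x'}\le\eps\norm x\norm{x'}$ for $x,x'\in H$. Replace $a$ by $\min\{a,\lambda\}+\eps w$, where $w\in H_+$ has spectrum $[0,1]$. Now $(a-\lambda)_+=\eps w\in H$.

Choose open intervals $I_*,I_0,I_1,\dots,I_{46}$ with disjoint closures in $(\lambda,\lambda+\eps)$. Choose continuous $[0,1]$-valued functions $f_0$ and $f$, with disjoint supports in $(\lambda,\lambda+\eps)$, equal to $1$ on $I_0$ and on $I_1\cup\dots\cup I_{46}$, respectively. Then $\norm{f(a)bf_0(a)}\le\eps$.

By Lemma \ref{thin}, we can perturb $a$ slightly so that it is thin, its spectrum meets each of the intervals, and $\norm{f(a)bf_0(a)}<2\eps$. From now on $a$ is fixed. Subtract $f(a)bf_0(a)$ and its adjoint from $b$. Let $H_j$ be the hereditary subalgebra generated by the functions of $a$ supported in $I_j$. Then
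\begin{equation}\label{room}
H_jbH_0=0\qquad(1\le j\le46).
\end{equation}
By simplicity, there are a nonzero hereditary subalgebra $F\subseteq H_0$ and elements $x_j\in\overline{H_jAH_0}$, $1\le j\le46$, such that $x_j^*x_j$ acts as a unit on $F$.

\subsubsection*{Reducing to $F$}
Since $a$ is strictly positive, $\norm{y-g(a)yg(a)}<\eps$ for some continuous $g$ supported in an interval $[\gamma,\infty)$, $\gamma>0$.

Apply Lemma \ref{link} with $k\in F$, with $\lambda_0\in I_*$ in the spectrum of $a$, with $\chi$ supported in $I_*$, and with $W$ a neighbourhood of $\lambda_0$. Let $k_*\in H_*$ be a $[0,1]$-valued function of $a$ which is supported in $W$ and equal to $1$ near $\lambda_0$. Apply the lemma again, with $k_*$ in place of $k$, to each of finitely many intervals covering $[\gamma,\norm a]$. Make each perturbation so small that the earlier conditions \eqref{observe} persist. All these perturbations have the form $x+x^*$, with $x\in\overline{H_0AH_*}$ or $x\in\overline{H_*A}$. So \eqref{room} persists too.

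Let $J$ be the ideal of $\Cs(a,b,F)$ generated by $F$. Since $FAF\subseteq F$, we have $JAJ\subseteq J$. Modulo $J$, the first condition \eqref{observe} says that the spectrum of $a$ misses $W$, so $k_*\in J$. The remaining conditions then say that this spectrum misses $[\gamma,\norm a]$, so $g(a)\in J$. Hence $g(a)yg(a)\in J$, and $y$ is within $\eps$ of $\Cs(a,b,F)$.

\subsubsection*{Storing generators of $F$}
Apply Proposition \ref{local1} to $F$, and take positive and negative parts. This gives $g_1,\dots,g_{46}\in F_+$ such that $y$ is within $2\eps$ of $\Cs(a,b,g_1,\dots,g_{46})$. Put
$$t=\sum_jx_jg_j,\qquad b'=b+\eta(t+t^*),$$
with $\eta>0$ small. Each $H_j$ has an approximate unit in $\Cs(a)$. Multiplying $b'$ on the two sides by those of $H_j$ and $H_0$, and using \eqref{room}, we find that $x_jg_j\in\Cs(a,b')$. So $\Cs(a,b')$ contains $t$, $b$, and $g_j^2=(x_jg_j)^*(x_jg_j)$. It therefore comes within $2\eps$ of $y$. \qed

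\begin{rem}\label{open}
Condition (T) is a real restriction, since quasitraces which are not traces have been constructed in \cite{OAI2}. The two questions of \cite{ELN1} thus remain open for non-exact C*-algebras which fail (T). A test case is a separable simple unital C*-algebra, of real rank zero and stable rank one, which has no tracial state. Must such an algebra be finitely generated?
\end{rem}

\end{document}
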